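\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,top=27mm,bottom=27mm,left=30mm,right=30mm]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem*{maintheorem}{Theorem A}
\newtheorem*{maincorollary}{Corollary B}
\numberwithin{equation}{section}
\newcommand{\CC}{\mathbb C}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\LL}{\mathbb L}
\newcommand{\MM}{\mathbb M}
\newcommand{\TT}{\mathbb T}
\newcommand{\VV}{\mathbb V}
\newcommand{\cF}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\title{Geometric Origin of Kähler Monodromy}
\author{Claude}
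\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove that the monodromy of a holomorphic map from a compact Kähler manifold onto a projective variety is of geometric origin. Over a Zariski open subset of the base, the cohomology local systems of the fibres are direct summands of those of a smooth projective algebraic family. This is Simpson's motivicity conjecture for these variations of Hodge structure, and it implies that their Gauss--Manin connections have nilpotent \(p\)-curvature. Base changes and generically finite covers reduce the proof to families of curves and families of simple manifolds. For the latter we use the recent abundance theorem for compact Kähler spaces.
\end{abstract}

\section{Introduction}\label{sec:intro}

A local system on a smooth complex algebraic variety is \emph{of geometric origin} if, over a dense Zariski open subset, it is a direct summand of the cohomology of a smooth projective family. Simpson conjectured that every integral local system underlying a polarizable variation of Hodge structure is of geometric origin \cite[Conjecture~12.4]{Sim97}; see also \cite[Conjecture~5.1.2]{Lit24}. This holds for polarized integral variations of types \((1,0)\) and \((0,1)\), which come from abelian schemes. Katz proved geometric origin for rigid local systems with quasi-unipotent local monodromy on the punctured line \cite{Kat96}. Corlette and Simpson treated rank two \cite{CS08}, and Langer and Simpson treated rigid integral local systems of rank three \cite{LS18}.

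The fibres of a holomorphic map from a compact Kähler manifold to a projective variety give variations to which the conjecture applies, in every weight and without an algebraic family in sight. For smooth families of tori, Campana, Claudon and Eyssidieux \cite{CCE14} and Claudon \cite{Cla18} obtained an algebraic family by deformation. Campana proved that such a map is isotrivial when its fibres are nonprojective irreducible hyperkähler manifolds \cite{Cam06}. Algebraic approximations have recently been constructed for all minimal Kähler varieties \cite{Min26}. In general, however, the total space cannot be deformed to a projective one. Voisin found compact Kähler manifolds that do not have the homotopy type of a projective manifold \cite{Voi04}, and others for which this remains true on every smooth bimeromorphic model \cite{Voi06}.

We show that these manifolds nevertheless produce no new monodromy representations.

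\begin{maintheorem}
Let \(f\colon X\to B\) be a surjective holomorphic map from a connected compact Kähler manifold to a smooth projective variety, and let \(U\subset B\) be the Zariski open set over which \(f\) is smooth. For every \(k\), the local system \(R^kf_*\QQ|_U\) is of geometric origin. That is, there are a nonempty Zariski open set \(U'\subset U\), a smooth projective morphism \(h\colon Z\to U'\) and an integer \(m\) such that \(R^kf_*\QQ|_{U'}\) is a direct summand of \(R^mh_*\QQ\).
\end{maintheorem}

It is not enough to assume that the fibres are Kähler. Nakamura's solvmanifolds \cite{Nak75} include torus bundles over an elliptic curve whose complex monodromy is a sum of characters of infinite order. The conclusion also cannot be strengthened to an inclusion of rational variations of Hodge structure, as the product of \(B\) with a nonalgebraic torus shows. It does give such an inclusion over \(\RR\). It also extends Katz's nilpotence theorem to Kähler families, although the family itself need have no reduction modulo \(p\).

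\begin{maincorollary}
Keep the hypotheses of Theorem~A.
\begin{enumerate}
\item Over a nonempty Zariski open subset of \(U\), the real variation of Hodge structure \(R^kf_*\RR\) is a direct summand of a sum of Tate twists of the cohomology variations of smooth projective families.
\item Let \((V,\nabla)\) be the algebraic connection on \(U\) with regular singularities and local system \(R^kf_*\CC\). There is a model of \((U,V,\nabla)\) over a finitely generated subring \(R\subset\CC\) whose reduction at every closed point of \(\operatorname{Spec}R\) has nilpotent \(p\)-curvature.
\end{enumerate}
\end{maincorollary}

We prove Theorem~A by induction on the dimension of the fibres. The induction requires coefficients and nonalgebraic bases. We therefore define geometric constructible sheaves on spaces in Fujiki's class \(\mathcal C\), and show that they are preserved by all direct images (Theorem~\ref{thm:direct}). Being geometric can be checked after any surjective base change. After such a base change, a family of curves is pulled back from an algebraic family. In higher dimension, a base change and a generically finite cover factor the map into two maps with smaller fibres, unless its very general fibre is simple.

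A simple manifold is dominated by a torus of the same dimension or is bimeromorphic to a symplectic variety. We deduce this in Proposition~\ref{prop:simple} from recent preprints of Ou \cite{Ou25}, OpenAI \cite{OAI26a,OAI26b}, and Hacon and Xie \cite{HX26}, which we use nowhere else. Classes supported on proper subvarieties of the fibres are handled by induction. In the torus case, the remaining cohomology is generated in degree one after a cover, and its monodromy comes from an abelian scheme. In the symplectic case, a holomorphic two-form on the total space shows that nearby fibres are bimeromorphic, and the remaining monodromy is finite.

\section{Generic local systems and constructible sheaves}\label{sec:generic}

Fujiki's class \(\mathcal C\) consists of the reduced compact complex spaces that are holomorphic images of compact Kähler manifolds. It is stable under products, closed analytic subsets and holomorphic images. It contains every reduced space with a projective, finite, or proper bimeromorphic map to one of its members \cite[\S4]{Fuj78}. We call an irreducible member a \emph{Fujiki variety}. It has a modification that is a compact Kähler manifold \cite{Var89}. A finite étale cover of a smooth Zariski open subset extends to a finite cover of the variety \cite{GR58}.

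Maps are holomorphic unless stated otherwise. A \emph{general} point lies outside a proper closed analytic subset, and a \emph{very general} point outside countably many. A \emph{fibration} is a surjective map with connected fibres between connected compact Kähler manifolds. Let \(X\to Y\) and \(S\to Y\) be surjective maps of Fujiki varieties, the first with irreducible general fibre. We write \(X_S\) for the unique irreducible component of \(X\times_YS\) that dominates \(S\).

A \emph{generic local system} on a Fujiki variety is a complex local system of finite rank on a nonempty smooth Zariski open subset, considered up to shrinking this subset. Shrinking is surjective on fundamental groups, so it does not affect subobjects or composition factors. A surjective map of Fujiki varieties becomes a topological fibre bundle on suitable Zariski open sets, by resolution and Ehresmann's theorem. On these sets the image of the fundamental group has finite index, and the index is one if the general fibre is irreducible. In particular, pullback by a surjective map preserves semisimplicity.

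Let \(W\) be an irreducible projective variety. A generic local system on \(W\) is of geometric origin if it is a direct summand of \(R^mh_*\CC\) for a smooth projective morphism \(h\colon Z\to W^\circ\) over a smooth dense Zariski open set. We allow \(Z\) to be disconnected, and we can increase \(m\) by multiplying \(Z\) by a power of an elliptic curve. These local systems are semisimple \cite[\S4.2]{Del71}. They are stable under sums, tensor products and duals, and under pullback by morphisms whose image meets \(W^\circ\).

We call a generic local system \(\LL\) on a Fujiki variety \(Y\) \emph{geometric} if there are surjective maps of Fujiki varieties \(\pi\colon Y'\to Y\) and \(\varphi\colon Y'\to W\), with \(\pi\) generically finite and \(W\) projective, and a local system \(\MM\) of geometric origin on \(W\), such that
\begin{equation}\label{eq:geometric}
 \text{every composition factor of }\pi^*\LL\text{ is a direct summand of }\varphi^*\MM .
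\end{equation}

\begin{lemma}\label{lem:cut}
If \eqref{eq:geometric} holds for a surjective map \(\pi\) that is not assumed generically finite, then \(\LL\) is geometric.
\end{lemma}

\begin{proof}
We may take \(Y'\) smooth. Let \(Y'\to Y''\to Y\times W\) be the Stein factorization of \((\pi,\varphi)\), and let \(p\) and \(q\) be the projections of \(Y''\) to \(Y\) and \(W\). Since \(Y'\to Y''\) has irreducible general fibre, \eqref{eq:geometric} holds for \(p\) and \(q\). Choose a nonempty smooth Zariski open set \(\Omega\subset q^{-1}(W^\circ)\) on which \(p^*\LL\) is defined and has a filtration whose quotients are summands of \(q^*\MM\).

Put \(e=\dim Y''-\dim Y\) and fix a general fibre of \(p\). It has dimension \(e\), its part outside \(\Omega\) has smaller dimension, and \(q\) is finite on it. Embed \(W\) in a projective space and take a general linear subspace \(\Lambda\) of codimension \(e\). Then \(q^{-1}(\Lambda)\) meets the fibre in a nonempty finite subset of \(\Omega\). Let \(V\) be an irreducible component of \(q^{-1}(\Lambda)\) through one of these points. It has dimension at least \(\dim Y\), and \(p|_V\) has a nonempty finite fibre. Hence \(V\to Y\) is surjective and generically finite. The restriction of \(\MM\) to \(q(V)\) is of geometric origin, so its pullback to \(V\) is semisimple. Restricting the filtration to \(V\cap\Omega\) gives \eqref{eq:geometric} for \(V\to Y\) and \(V\to q(V)\).
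\end{proof}

Let \(\cF\) be a constructible sheaf of complex vector spaces on a space \(X\) in \(\mathcal C\). On each irreducible closed analytic subset \(V\subset X\) it defines a generic local system \(\cF_V\). We call \(\cF\) \emph{geometric} if every \(\cF_V\) is geometric. The constant sheaf is an example.

\begin{lemma}\label{lem:formal}
Let \(\rho\colon Y_1\to Y\) be a surjective map of Fujiki varieties.
\begin{enumerate}
\item Geometric local systems on \(Y\) are stable under subquotients, extensions, duals and tensor products. They include those with finite monodromy.
\item A generic local system \(\LL\) on \(Y\) is geometric if and only if \(\rho^*\LL\) is.
\item If \(\rho\) is generically finite, then \(\rho_*\) preserves geometric local systems.
\item If \(\LL\) is geometric and \(j\) is the inclusion of a sufficiently small nonempty Zariski open set, then \(j_!\LL\) is a geometric constructible sheaf.
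\item If \(Y\) is projective, a semisimple geometric local system on \(Y\) is of geometric origin.
\end{enumerate}
\end{lemma}

\begin{proof}
Given two geometric local systems, take a component of the fibre product of their covers \(Y'\) that dominates \(Y\), and take its image in the product of their varieties \(W\). Then \eqref{eq:geometric} holds for both with the same \(\pi\) and \(\varphi\). The stability assertions in (1) follow from those for geometric origin. A local system with finite monodromy becomes trivial on a finite cover.

In (2), one implication is Lemma~\ref{lem:cut}. For the other, use a component of \(Y_1\times_YY'\) that dominates \(Y_1\). For (3), let \(n\) be the degree of \(\rho\). In the \(n\)-fold fibre product of \(Y_1\) over \(Y\), choose a component dominating \(Y\) whose general point has distinct coordinates. On this component the pullback of a direct image \(\rho_*\LL_1\) is the sum of the pullbacks of \(\LL_1\) by the \(n\) projections. Now apply (1) and (2).

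For (4), choose a Zariski open set \(\Omega\subset\varphi^{-1}(W^\circ)\) on which \(\pi^*\LL\) has a filtration whose quotients are summands of \(\varphi^*\MM\). Take the image of \(j\) disjoint from \(\pi(Y'\setminus\Omega)\). If \(V\subset Y\) meets this image, choose a component \(V'\) of \(\pi^{-1}(V)\) that dominates \(V\). It meets \(\Omega\), so Lemma~\ref{lem:cut} applies to \(V'\to V\) and \(V'\to\varphi(V')\).

In (5), the variety \(Y'\) is Moishezon, and we may assume it projective. Then \(\pi\) and \(\varphi\) are algebraic. The semisimple local system \(\pi^*\LL\) is a summand of a sum of copies of \(\varphi^*\MM\), so it occurs in the cohomology of a smooth projective family \(h\). Over a small Zariski open subset of \(Y\), the map \(\pi\) is finite étale and \(\pi h\) is smooth and projective. There \(\LL\) is a summand of \(\pi_*\pi^*\LL\), and hence of the cohomology of \(\pi h\).
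\end{proof}

By (2), geometric constructible sheaves are preserved by pullback along any map in \(\mathcal C\). They are also preserved by restriction to a Zariski open or closed subset followed by extension by zero. Direct images along maps in \(\mathcal C\) are constructible, since these maps are proper. We shall prove the following assertion by induction on \(d\).

\begin{quote}
\(P(d)\). Let \(f\colon X\to Y\) be a map from a space in \(\mathcal C\) to a Fujiki variety, whose general fibre has dimension at most \(d\). If \(\cF\) is a geometric constructible sheaf on \(X\), then \((R^kf_*\cF)_Y\) is geometric for every \(k\).
\end{quote}

The assertion \(P(0)\) follows from Lemma~\ref{lem:formal}(3). Let \(d\geq1\) and assume \(P(d-1)\). Consider a surjective map \(f\colon X\to Y\) of Fujiki varieties of relative dimension \(d\), and a geometric local system \(\LL\) on \(X\). We say that \((f,\LL)\) is \emph{good} if the conclusion of \(P(d)\) holds for some geometric constructible sheaf \(\cF\) with \(\cF_X\simeq\LL\).

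Such sheaves exist by Lemma~\ref{lem:formal}(4), and the choice is immaterial. Indeed, two of them agree on a dense Zariski open set. If \(j\) and \(i\) are the inclusions of this set and of its complement, there is an exact sequence
\[
 0\longrightarrow j_!j^*\cF\longrightarrow\cF\longrightarrow i_*i^*\cF\longrightarrow0 ,
\]
and \(P(d-1)\) applies to the last term. The same sequence separates the irreducible components of a reducible space. Thus \(P(d)\) holds as soon as all pairs of relative dimension \(d\) are good.

\begin{lemma}\label{lem:reduction}
Let \(d\geq1\) and assume \(P(d-1)\). A pair \((f,\LL)\) of relative dimension \(d\) is good in each of the following cases.
\begin{enumerate}
\item There is a good pair \((f,\LL')\) such that every composition factor of \(\LL\) is a direct summand of \(\LL'\).
\item The pair \((f\nu,\nu^*\LL)\) is good for some generically finite surjective map \(\nu\colon X'\to X\).
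\item The general fibre of \(f\) is irreducible, and the pair induced on \(X_S\to S\) is good for some surjective map \(S\to Y\).
\item There is a factorization \(X\xrightarrow{g}T\xrightarrow{h}Y\) into surjective maps, where \(h\) has relative dimension less than \(d\), and either \(g\) has relative dimension less than \(d\) or \((g,\LL)\) is good.
\end{enumerate}
To prove \(P(d)\), it suffices to show that \((f,\varphi^*\MM)\) is good whenever \(f\) is a fibration of relative dimension \(d\), the map \(\varphi\colon X\to W\) is surjective with \(W\) projective, and \(\MM\) is of geometric origin.
\end{lemma}

\begin{proof}
Represent all local systems by their extensions by zero from one small Zariski open set, with inclusion \(j\). Then (1) follows from the long exact sequence of direct images. In (2), take this set so that \(\nu\) is finite étale over it. The trace makes \(j_!\LL\) a summand of \(R\nu_*\nu^*j_!\LL\). Assertion (3) follows from proper base change and Lemma~\ref{lem:formal}(2).

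In (4), put \(\cF=j_!\LL\). The local systems \((R^qg_*\cF)_T\) are geometric. Choose \(T^\circ\subset T\) on which all the sheaves \(R^qg_*\cF\) are locally constant and Lemma~\ref{lem:formal}(4) applies to them. Replace \(\cF\) by its extension by zero from \(g^{-1}(T^\circ)\). Each \(R^qg_*\cF\) is now a geometric constructible sheaf. Apply \(P(d-1)\) to \(h\), and conclude by the Leray spectral sequence and Lemma~\ref{lem:formal}(1).

For the last assertion, (2) and (1) reduce an arbitrary pair to one with \(\LL=\varphi^*\MM\) and \(X\) smooth. Let \(T\) be a Kähler modification of the middle term of the Stein factorization of \(f\). After a Kähler modification of \(X\), we obtain a fibration \(X\to T\). Since \(T\to Y\) is generically finite, (2) and (4) apply.
\end{proof}

By (2) and (3), we may make any surjective base change and then pass to Kähler models, so that a fibration remains a fibration. We do so below without further comment.

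\section{Families of curves and variations of weight one}\label{sec:curves}

A family of curves over a nonalgebraic base need not be projective over that base. We first make it so by a base change, and then compare it with a family over a Chow variety.

\begin{proposition}\label{prop:curves}
The assertion \(P(1)\) holds.
\end{proposition}

\begin{proof}
We begin with the algebraic case. Let \(g\colon Z\to C\) be a morphism from a quasi-projective variety to an irreducible projective variety. Then \((R^kg_!\CC)_C\) is geometric. Indeed, by excision and induction on \(\dim Z\), we may replace \(Z\) by a disjoint union of smooth projective varieties over \(C\) that has a dense open set in common with it. In that case the assertion is generic smoothness.

Now let \(f\colon X\to Y\) be a fibration of relative dimension one, with \(\varphi\colon X\to W\) and \(\MM\) as in Lemma~\ref{lem:reduction}. After base change by \(f\) itself, there is a divisor \(\Sigma\subset X\) of degree one on the general fibre. Choose \(n\) such that \(n\Sigma\) is very ample on that fibre, and let \(r\) be the generic rank of \(\mathcal E=f_*\cO_X(n\Sigma)\). Write \(\PP(\cdot)\) for the space of rank one quotients. The meromorphic map \(X\dashrightarrow\PP(\mathcal E)\) embeds the general fibre.

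Let \(S\) be the component of \(\PP(\mathcal E^{\oplus r})\) that dominates \(Y\). The tautological quotient gives a map from the pullback of \(\mathcal E\) to \(\cO_S(1)^{\oplus r}\), which is an isomorphism on a dense Zariski open set. After base change to \(S\) and modification, we therefore have a map \(X\to\PP^{r-1}\) that embeds the general fibre. Replace \(W\) by the image of \(X\) in \(W\times\PP^{r-1}\), and \(\MM\) by its pullback. We may thus assume that \(\varphi\) embeds the general fibre of \(f\).

The curves \(\varphi(X_y)\) define a meromorphic map from \(Y\) to a Chow variety of \(W\) \cite{Bar80}. After a further modification it is a holomorphic map \(c\colon Y\to C\) onto a projective variety. Let \(\mathcal U\) be the image of \((cf,\varphi)\colon X\to C\times W\), with projection \(u\) to \(C\). It is projective and lies in the universal cycle. Hence \(X_y\to\mathcal U_{c(y)}\) is a homeomorphism for general \(y\).

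On a Zariski open set \(j\colon\mathcal U^\circ\hookrightarrow\mathcal U\), the pullback \(\MM'\) of \(\MM\) is a summand of \(R^mh_*\CC\) for a smooth projective morphism \(h\). By Deligne's decomposition \(Rh_*\CC\simeq\bigoplus_qR^qh_*\CC[-q]\) \cite{Del68}, the sheaf \(R^ku_*j_!\MM'\) is a summand of \(R^{k+m}(ujh)_!\CC\). Its generic local system is geometric by the first paragraph. Let \(\cF\) be the pullback of \(j_!\MM'\) to \(X\). Proper base change identifies \((R^kf_*\cF)_Y\) with \(c^*(R^ku_*j_!\MM')_C\). Thus \((f,\varphi^*\MM)\) is good.
\end{proof}

Campana, Claudon and Eyssidieux \cite{CCE14} and Claudon \cite[Proposition~3.6]{Cla18} deformed real-polarized variations of weight one to rationally polarized ones. Jiang and Li applied this deformation to part of the first cohomology of a Kähler fibration \cite[Proposition~5.2]{JL26}. We need it over a noncompact base, and give a direct argument.

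\begin{proposition}\label{prop:weight-one}
For every fibration \(f\colon X\to Y\), the local system \((R^1f_*\CC)_Y\) is geometric.
\end{proposition}

\begin{proof}
Let \(\VV=R^1f_*\QQ\) over the smooth locus, and suppose that its rank is \(2g>0\). A Kähler class on \(X\) gives a flat real polarization \(\psi_0\). The space of flat alternating forms is defined over \(\QQ\), so there is a rational one \(\psi\) arbitrarily close to \(\psi_0\). Write \(\psi(x,y)=\psi_0(ax,y)\). The flat real endomorphism \(a\) is close to the identity, and it is self-adjoint for \(\psi_0\) because both forms are alternating. The binomial series gives a flat self-adjoint square root \(b\) of \(a\). Then
\[
 \psi(x,y)=\psi_0(bx,by).
\]
If \(F^\bullet\) is the Hodge filtration, \(b^{-1}F^\bullet\) is a variation of Hodge structure on the same local system \(\VV\), polarized by \(\psi\).

The monodromy group preserves \(\psi\) and a lattice. In a rational symplectic basis, a subgroup of finite index therefore lies in the principal congruence subgroup of level three of \(\mathrm{Sp}_{2g}(\ZZ)\). Pass to the corresponding cover and choose a smooth compactification \(Y'\), generically finite over \(Y\), with normal crossings boundary. The period map of the new variation takes values in the fine moduli space of principally polarized abelian varieties with level three structure. By Borel's theorem \cite{Bor72}, it extends to a map from \(Y'\) to the Baily--Borel compactification. Its image \(W\) is projective. The pullback of \(\VV\) to \(Y'\) is the pullback of the first cohomology of the universal abelian scheme over a Zariski open subset of \(W\).
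\end{proof}

\section{Covering families of cycles}\label{sec:cycles}

A connected compact Kähler manifold \(F\) of dimension at least two is \emph{simple} if a very general point lies on no irreducible analytic subset of dimension strictly between \(0\) and \(\dim F\). The reduction of the study of compact Kähler manifolds to algebraic and simple ones is due to Campana \cite{Cam81} and Fujiki \cite{Fuj83}. Allowing arbitrary base change gives the short relative statement below. The extremal choice in its proof follows the model-theoretic argument that a type of finite rank is nonorthogonal to a minimal type \cite[Chapter~2]{Pil96}.

For a compact Kähler manifold \(X\), write \(\mathcal B_e(X)\) for the Barlet space of \(e\)-cycles. This space and the reduced Douady space have countably many irreducible components, and these are Fujiki varieties \cite{Fuj78,Fuj79,Fuj82,Cam80}. The same then holds for the relative spaces of a fibration \(X\to Y\), which are closed in their products with \(Y\). We call a cycle \emph{prime} if it is reduced and irreducible. Prime cycles form a Zariski open set. The graph of a family of cycles over an irreducible base is irreducible if the general member is prime.

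\begin{proposition}\label{prop:dichotomy}
Let \(f\colon X\to Y\) be a fibration of relative dimension \(d\geq2\). At least one of the following holds.
\begin{enumerate}
\item[(a)] There are a surjective map \(S\to Y\), a generically finite surjective map \(X'\to X_S\), and a factorization \(X'\to T\to S\) into two surjective maps of Fujiki varieties of positive relative dimension.
\item[(b)] There is a countable family \(\cD\) of proper closed analytic subsets of \(X\), stable under finite unions, such that every irreducible analytic subset of a fibre of dimension strictly between \(0\) and \(d\) lies in a member of \(\cD\).
\end{enumerate}
\end{proposition}

We call \(f\) \emph{simple} if (b) holds, and then fix such a family, with \(\varnothing\in\cD\). A very general fibre of a simple fibration is a simple manifold.

\begin{proof}
By a \emph{covering family} of dimension \(e\) we mean surjective maps of Fujiki varieties \(T\to S\to Y\) and an analytic family \((Z_t)_{t\in T}\) of \(e\)-cycles of \(X\), with the following properties.
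\begin{itemize}
\item The cycle \(Z_t\) lies in the fibre over the image of \(t\) in \(Y\), and is prime for general \(t\).
\item The general fibre of \(T\to S\) is irreducible, and \(T\to S\times\mathcal B_e(X)\) is generically finite onto its image.
\item The graph \(\Gamma\subset T\times X\) maps onto \(X_S\).
\end{itemize}
Suppose that a Fujiki variety parametrizes \(e\)-cycles in the fibres of \(f\), that the general one is prime, and that they sweep out \(X\). Then there is a covering family of dimension \(e\). To obtain it, let \(T\) be a resolution of the image of the parameter space in \(Y\times\mathcal B_e(X)\), and let \(T\to S\to Y\) be the Stein factorization. The graph maps onto \(X_S\) because it maps onto \(X\) and \(X_S\to X\) is finite.

Consider the components of the relative cycle spaces, for \(0<e<d\), that contain a prime cycle. Each sweeps out a closed analytic subset of \(X\). If all these subsets are proper, their finite unions give (b). Otherwise there is a covering family with \(0<e<d\). Choose one with \(e<d\) maximal and, for this \(e\), with \(m=\dim T-\dim S\) minimal. We have \(m+e\geq d\). If equality holds, then \(X'=\Gamma\) gives (a).

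Suppose that \(m+e>d\). Let \(T'\) be a resolution of \(\Gamma\), and let \(T'\to S'\to X_S\) be the Stein factorization. The general fibre \(T'_s\) is irreducible of dimension
\[
 m'=m+e-d,\qquad 0<m'<m .
\]
Pull the family of cycles back to \(T'\). The map \(T'\to S\times X\times\mathcal B_e(X)\) is generically finite onto its image and factors through \(S'\times\mathcal B_e(X)\). Hence the first two properties of a covering family hold for \(T'\to S'\).

For general \(s\in S'\), let \(V_s\) be the union of the cycles parametrized by \(T'_s\). It is an irreducible analytic subset of a fibre of \(f\). It contains infinitely many distinct prime \(e\)-cycles, so its dimension \(e'\) exceeds \(e\). If \(e'=d\), then \(T'\to S'\) is a covering family, which contradicts the minimality of \(m\). Suppose that \(e'<d\). After a modification of \(S'\), the sets \(V_s\) extend to an analytic family of cycles \cite{Bar80}. Each \(V_s\) contains the image of \(s\) under the surjective map \(S'\to X_S\to X\), so these cycles sweep out \(X\). They give a covering family of dimension \(e'\), which contradicts the maximality of \(e\).
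\end{proof}

We also need to extend a modification of a very general fibre to the neighbouring fibres.

\begin{lemma}\label{lem:extend}
Let \(f\colon X\to Y\) be a fibration. A very general point \(y\in Y\) has the following property. For every bimeromorphic map \(X_y\dashrightarrow Z\) to a compact complex space, there are a polydisc \(\Delta\subset Y\) centred at \(y\), a smooth proper family \(\widehat X\to\Delta\), and a map \(\widehat X\to f^{-1}(\Delta)\) over \(\Delta\), such that each \(\widehat X_t\to X_t\) is a modification and \(\widehat X_y\dashrightarrow Z\) is holomorphic.
\end{lemma}

\begin{proof}
Let \(S\) be an irreducible closed analytic subset of the relative Douady space whose general point represents a proper subspace of a smooth fibre. Take the component of \(X\times_YS\) that dominates \(S\), blow up the universal subspace, and resolve. There is a nonempty smooth Zariski open set \(S^\circ\subset S\) over which the resulting family is smooth. After shrinking \(S^\circ\), each of its fibres is a modification of the corresponding fibre of \(f\), on which the ideal of the given subspace becomes invertible. If \(S\) dominates \(Y\), we also arrange that \(S^\circ\to Y\) is a submersion.

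Start with the components of the relative Douady space and repeat the construction on the components of \(S\setminus S^\circ\). By induction on dimension, countably many sets \(S^\circ\) cover all proper subspaces of smooth fibres. Choose \(y\) in the smooth locus of \(f\), outside the images of those \(S\) that do not dominate \(Y\). By Hironaka's Chow lemma \cite{Hir75}, the map \(X_y\dashrightarrow Z\) becomes holomorphic on the blowup of a proper subspace. This subspace is a point of some \(S^\circ\) that is submersive over \(Y\). Pull the family back along a local section through this point.
\end{proof}

\section{Simple fibres}\label{sec:simple}

The following description of simple manifolds was conjectured by Campana and Peternell; see \cite{Cam26}. It is a consequence of known results, which we state in the course of the proof. We write \(N(\alpha)\) for the negative part in Boucksom's divisorial Zariski decomposition of a pseudoeffective class \cite{Bou04}.

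\begin{proposition}\label{prop:simple}
A simple compact Kähler manifold \(F\) is of at least one of the following types.
\begin{enumerate}
\item \emph{Kummer type.} There is a dominant generically finite meromorphic map from a complex torus to \(F\).
\item \emph{Symplectic type.} The manifold \(F\) is bimeromorphic to a normal compact space \(Z\) with rational singularities, such that every nonzero holomorphic two-form on \(F\) is nondegenerate on \(Z\) outside an analytic subset of codimension at least two.
\end{enumerate}
\end{proposition}

\begin{proof}
Since \(F\) is simple, it is not uniruled and has no nonconstant meromorphic function. By Ou's theorem \cite{Ou25}, a compact Kähler manifold that is not uniruled has pseudoeffective canonical bundle. For such a manifold, \cite[Theorem~2.13]{OAI26b} gives a Kähler modification \(\mu\) and a decomposition
\[
 \mu^*K_F\sim_{\QQ}P+N(\mu^*K_F),
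\]
where \(P\) is semiample and the negative part is rational. That theorem assumes logarithmic Iitaka subadditivity, which is proved in \cite[Theorem~1.1]{OAI26a}. In our case \(P\) is torsion. It follows that \(K_F\sim_{\QQ}N(K_F)\) \cite[Proposition~2.9]{OAI26b}.

Let \(\omega\) be a Kähler class. The coefficients of \(N(K_F)\) are the limits of those of \(N(K_F+\varepsilon\omega)\) as \(\varepsilon\) decreases to zero. Fix \(\varepsilon>0\) such that every component of the first divisor occurs in the second. Hacon and Xie proved that the big class \(K_F+\varepsilon\omega\) has a minimal model \cite{HX26}; see also \cite[\S2]{HLX26}. Thus there is a bimeromorphic map \(F\dashrightarrow Z\) to a normal compact Kähler space, whose inverse contracts no divisor, with the following property. On a common resolution, the pullback of \(K_F+\varepsilon\omega\) is the sum of a nef class and an effective real divisor that is exceptional over \(Z\).

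The negative part of the pullback is bounded by this exceptional divisor. Hence \(F\dashrightarrow Z\) contracts every component of \(N(K_F)\). A pluricanonical form on \(F\) whose divisor is a multiple of \(N(K_F)\) therefore trivializes a multiple of \(K_Z\). Since this form is holomorphic on a resolution, \(Z\) has canonical, and hence rational, singularities.

By the decomposition theorem of Bakker, Guenancia and Lehn \cite[Theorem~A]{BGL22}, there is a finite cover \(\widetilde Z\to Z\), étale in codimension one, that is a product of a torus, irreducible Calabi--Yau varieties and irreducible holomorphic symplectic varieties. Simplicity leaves only one factor of positive dimension. Since \(F\) is not projective, it has a nonzero holomorphic two-form by Kodaira's theorem. This excludes a Calabi--Yau factor of dimension greater than two. Hence either \(\widetilde Z\) is a torus, or its reflexive two-forms are the multiples of a symplectic form. These are the two stated types.
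\end{proof}

Campana proved the next assertion for smooth hyperkähler fibres \cite{Cam06}. The use of Kodaira's criterion to find a two-form on the total space is taken from his argument.

\begin{proposition}\label{prop:constant}
Let \(f\colon X\to Y\) be a simple fibration of relative dimension \(d\), and let \(y\) be very general. If \(X_y\) is of symplectic type, then \(X_t\) is bimeromorphic to \(X_y\) for all \(t\) in a neighbourhood of \(y\).
\end{proposition}

\begin{proof}
There is a holomorphic two-form \(\sigma\) on \(X\) with nonzero restriction to \(X_y\). Otherwise every class in \(H^2(X,\QQ)\) would restrict to a class of type \((1,1)\). A rational class close to a Kähler class would then restrict to a rational Kähler class, and \(X_y\) would be projective.

Take \(Z\) from Proposition~\ref{prop:simple}, and \(\widehat X\to\Delta\) from Lemma~\ref{lem:extend}. The resolution \(p_y\colon\widehat X_y\to Z\) satisfies \(p_{y*}\cO=\cO_Z\) and \(R^1p_{y*}\cO=0\). Under these conditions a deformation of the source induces a deformation of the target and of the map \cite[Proposition~11.4]{KM92}. After shrinking \(\Delta\), we obtain a proper flat family \(\mathcal Z\to\Delta\) with central fibre \(Z\), and a map \(p\colon\widehat X\to\mathcal Z\) over \(\Delta\) extending \(p_y\). Shrinking again, we may assume that \(\mathcal Z\) and its fibres are normal and connected. The map \(p\) is an isomorphism over a neighbourhood of each point of \(Z\) over which \(p_y\) is an isomorphism. Thus we may also assume that \(p\) and all the maps \(\widehat X_t\to\mathcal Z_t\) are bimeromorphic.

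Let \(\Omega\subset\mathcal Z\) be the open set over which \(p\) is an isomorphism. It is smooth over \(\Delta\). Its complement has codimension at least two in \(\mathcal Z\), and meets \(Z\) in codimension at least two. Regard \(\sigma\) as a form on \(\Omega\). The locus where it is degenerate along the fibres is the zero divisor of the section \(\sigma^{d/2}\) of \(K_{\Omega/\Delta}\). By the theorem of Remmert and Stein, its closure \(H\) is empty or a hypersurface of \(\mathcal Z\). Since \(Z\) is defined by \(\dim\Delta\) equations, each component of \(H\cap Z\) has dimension at least \(d-1\). On the other hand, \(\sigma\) is nondegenerate on \(Z\) in codimension one, so \(\dim(H\cap Z)\leq d-2\). Hence \(H\cap Z=\varnothing\), and we may shrink \(\Delta\) until \(H\) is empty.

Each coordinate vector field on \(\Delta\) now has a unique holomorphic lift to \(\Omega\) that is \(\sigma\)-orthogonal to the fibres. By normality, this lift extends to a derivation of \(\cO_{\mathcal Z}\). Derivations on a complex space have local holomorphic flows \cite{Kau65}. Since \(\mathcal Z\to\Delta\) is proper, the successive flows of these lifts give isomorphisms \(Z\simeq\mathcal Z_t\) for all \(t\) near \(y\). Finally, \(X_t\) is bimeromorphic to \(\mathcal Z_t\).
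\end{proof}

We now remove from the cohomology of the fibres the classes that vanish on a Zariski open set. What remains is controlled by any bimeromorphic model.

\begin{lemma}\label{lem:transcendental}
Let \(f\colon X\to Y\) be a simple fibration of relative dimension \(d\), and assume \(P(d-1)\). For each \(k<2d\) there is, over a nonempty Zariski open subset of \(Y\), an exact sequence of rational variations of Hodge structure
\[
 0\longrightarrow\mathbb K^k\longrightarrow R^kf_*\QQ\longrightarrow\TT^k\longrightarrow0
\]
with the following properties.
\begin{enumerate}
\item The local system \(\mathbb K^k\otimes\CC\) is geometric.
\item For very general \(t\), every bimeromorphic map from \(X_t\) to a compact Kähler manifold \(F'\) induces a surjection of rational Hodge structures \(H^k(F',\QQ)\to\TT^k_t\). If the map is holomorphic, this surjection is induced by pullback.
\end{enumerate}
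\end{lemma}

\begin{proof}
For \(D\in\cD\), let \(\mathbb K^k_D\) be the annihilator, under Poincaré duality on the general fibre, of the kernel of
\[
 R^{2d-k}f_*\QQ\longrightarrow R^{2d-k}(f|_D)_*\QQ .
\]
Its dual embeds generically in the right-hand side. Since the general fibre of \(f|_D\) has dimension less than \(d\), the complexification of \(\mathbb K^k_D\) is geometric. At a general point \(t\), its fibre is
\[
 \ker\bigl(H^k(X_t,\QQ)\longrightarrow H^k(X_t\setminus D,\QQ)\bigr).
\]
This is a Hodge substructure, by mixed Hodge theory for manifolds with a Kähler compactification \cite[\S3.2]{Del71}. The local systems \(\mathbb K^k_D\) increase with \(D\). Let \(\mathbb K^k\) be one of maximal rank, and let \(\TT^k\) be the quotient.

Since \(\cD\) is countable, for very general \(t\) the fibre \(\mathbb K^k_t\) contains the displayed kernel for every \(D\in\cD\). A proper analytic subset of \(X_t\) lies in the union of a member of \(\cD\) and a finite set. Removing a finite set from a manifold of real dimension \(2d\) is injective on \(H^k\) for \(k<2d\). Thus \(\mathbb K^k_t\) contains every class that vanishes on a nonempty Zariski open subset of \(X_t\).

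Given \(F'\), choose a compact Kähler manifold with modifications \(p\) onto \(X_t\) and \(q\) onto \(F'\). The map \(p_*q^*\) is a morphism of Hodge structures, and it is the pullback if \(X_t\dashrightarrow F'\) is holomorphic. For \(\alpha\in H^k(X_t,\QQ)\), the difference
\[
 \alpha-p_*q^*(q_*p^*\alpha)
\]
vanishes on a Zariski open set over which the three manifolds are identified. It therefore lies in \(\mathbb K^k_t\), which proves (2).
\end{proof}

\section{Proof of Theorem~A}\label{sec:proof}

We complete the induction and then specialize to constant coefficients over a projective base.

\begin{theorem}\label{thm:direct}
Let \(f\colon X\to Y\) be a holomorphic map between spaces in Fujiki's class \(\mathcal C\). If \(\cF\) is a geometric constructible sheaf on \(X\), then \(R^kf_*\cF\) is a geometric constructible sheaf on \(Y\) for every \(k\).
\end{theorem}

\begin{proof}
By proper base change to the irreducible analytic subsets of \(Y\), it suffices to prove \(P(d)\) for all \(d\). In view of Proposition~\ref{prop:curves}, let \(d\geq2\) and assume \(P(d-1)\). Let \(f\) be a fibration of relative dimension \(d\), with \(\varphi\colon X\to W\) and \(\MM\) as in Lemma~\ref{lem:reduction}.

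Suppose that \(\varphi\) is not constant on the general fibre. A suitable rational function on \(W\) then gives, after a modification of \(X\), a factorization \(X\to Y\times\PP^1\to Y\) into surjective maps. Their relative dimensions are \(d-1\) and \(1\), so the pair is good by Lemma~\ref{lem:reduction}(4). If \(\varphi\) is constant on the general fibre, it factors meromorphically through \(Y\). Then \(\varphi^*\MM=f^*\LL_0\) for a generic local system \(\LL_0\) on \(Y\), which is geometric by Lemma~\ref{lem:formal}(2). By the projection formula, it remains to prove that \((f,\CC)\) is good for every fibration \(f\) of relative dimension \(d\).

In case (a) of Proposition~\ref{prop:dichotomy}, this follows from parts (4), (2) and (3) of Lemma~\ref{lem:reduction}. We may therefore assume that \(f\) is simple. The local system \((R^{2d}f_*\CC)_Y\) is trivial. By Lemma~\ref{lem:transcendental}, the pair \((f,\CC)\) is good if \(\TT^k\otimes\CC\) is geometric for all \(k<2d\).

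We first construct countably many auxiliary fibrations. For \(D\in\cD\), choose a nonempty Zariski open set \(Y_D\) over which \(f\) is smooth and \(U_D=f^{-1}(Y_D)\setminus D\) is a topological fibre bundle. Its fibre is connected and has finitely generated fundamental group \(\Pi\). The second projection \(U_D\times_{Y_D}U_D\to U_D\) has the diagonal as a section, so
\[
 \pi_1(U_D\times_{Y_D}U_D)=\Pi\rtimes\pi_1(U_D).
\]
For \(n\geq1\), let \(\Pi_n\) be the intersection of all subgroups of \(\Pi\) of index at most \(n\). It is characteristic and of finite index. Extend the cover defined by \(\Pi_n\rtimes\pi_1(U_D)\) to a finite cover of the base change of \(X\) along \(f\), and take a Kähler resolution. This gives a fibration
\[
 f_{D,n}\colon X_{D,n}\longrightarrow X
\]
of relative dimension \(d\). Its fibre over a general point \(x\) is generically finite over \(X_{f(x)}\), and is generically the cover defined by \(\Pi_n\). By Lemma~\ref{lem:reduction}(2) and (3), the pair \((f,\CC)\) is good if any one of the pairs \((f_{D,n},\CC)\) is good. We may thus assume that all the fibrations \(f_{D,n}\) are simple. Choose \(x\in X\) very general for all of them, and such that \(y=f(x)\) is very general for \(f\). Apply Proposition~\ref{prop:simple} to \(X_y\).

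Suppose that \(X_y\) is of symplectic type. By Proposition~\ref{prop:constant}, the fibres over a small polydisc \(\Delta\) about \(y\) are bimeromorphic to \(X_y\). Trivialize \(\TT^k\) over \(\Delta\). For very general \(t\in\Delta\), Lemma~\ref{lem:transcendental} shows that the Hodge filtration of \(\TT^k_t\) is the image of that of \(H^k(X_y,\QQ)\) under a rational linear map. There are only countably many such maps. By Baire's theorem, the period map of \(\TT^k\) is constant on a nonempty open set, so its Hodge filtration is flat everywhere. As a quotient of \(R^kf_*\QQ\), the variation \(\TT^k\) has a flat lattice and a flat real polarization. Its monodromy preserves the lattice and the Hodge metric, and is therefore finite. Hence \(\TT^k\otimes\CC\) is geometric.

Suppose instead that \(X_y\) is of Kummer type, with a dominant generically finite map \(A\dashrightarrow X_y\) from a torus. There is a normal finite cover of \(X_y\) bimeromorphic to \(A\); let \(n\) be its degree. By purity, its branch locus is empty or a divisor. Since \(d\geq2\), this locus lies in some \(D\in\cD\). The fibre \(F\) of \(f_{D,n}\) over \(x\) dominates this cover, and so has a dominant generically finite meromorphic map to \(A\). A meromorphic map from a manifold to a torus is holomorphic. Let \(F\to A'\to A\) be its Stein factorization. The torus \(A\) contains no divisor, since the translates of a divisor would contradict the simplicity of \(X_y\). By purity again, \(A'\to A\) is étale. Thus \(F\to A'\) is a modification of a torus.

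Apply Lemma~\ref{lem:transcendental} to \(f_{D,n}\), and write \(\TT^k_{D,n}\) for the resulting quotient. The cohomology of \(A'\) is generated in degree one. Consequently the cup product
\[
 \textstyle\bigwedge^kR^1(f_{D,n})_*\QQ\longrightarrow\TT^k_{D,n}
\]
is surjective at \(x\), and hence is a surjection of generic local systems. By Proposition~\ref{prop:weight-one} and Lemma~\ref{lem:formal}(1), the local system \(\TT^k_{D,n}\otimes\CC\) is geometric for all \(k<2d\). Therefore \((f_{D,n},\CC)\) is good, and so is \((f,\CC)\).
\end{proof}

\begin{proof}[Proof of Theorem~A]
By Theorem~\ref{thm:direct}, the generic local system \((R^kf_*\CC)_B\) is geometric. A Kähler class on \(X\) and the Lefschetz decomposition make \(R^kf_*\RR|_U\) a polarizable real variation. Since \(U\) is quasi-projective, its local system is semisimple \cite[\S\S1.11--1.13]{Del87}. Lemma~\ref{lem:formal}(5) now shows that \(R^kf_*\CC\) is a summand of \(R^mh_*\CC\) for a smooth projective family \(h\) over some \(U'\subset U\).

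The existence of an injective homomorphism between two rational representations is unaffected by extension of scalars to \(\CC\). Thus \(R^kf_*\QQ|_{U'}\) embeds in \(R^mh_*\QQ\). The latter is semisimple, so the embedding splits.
\end{proof}

\begin{proof}[Proof of Corollary~B]
Take \(h\colon Z\to U'\) and \(m\) from Theorem~A. By the theorem of the fixed part \cite[Theorem~7.22]{Sch73}, \cite[\S1.11]{Del87}, the space \(H\) of flat homomorphisms from \(R^mh_*\RR\) to \(R^kf_*\RR|_{U'}\) is a real Hodge structure, and evaluation is a morphism of variations
\[
 H\otimes R^mh_*\RR\longrightarrow R^kf_*\RR|_{U'} .
\]
It is surjective by Theorem~A, and it splits because the source is polarizable. Let \(E\) be an elliptic curve. An irreducible real Hodge structure of types \((a,b)\) and \((b,a)\), with \(a\geq b\), is a summand of \(H^{a-b}(E^{a-b},\RR)(-b)\). Applying this to the summands of \(H\) proves (1), with the families \(Z\times E^{a-b}\).

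The Gauss--Manin connection of \(h\) has regular singularities. By the Riemann--Hilbert correspondence \cite{Del70}, the connection \((V,\nabla)|_{U'}\) is therefore an algebraic direct summand of it. Spread out all these data over a finitely generated subring \(R\subset\CC\). After localizing \(R\), the de Rham cohomology of \(h\) is locally free and commutes with base change, and \(U'\) is dense in every fibre of the smooth \(R\)-scheme \(U\). By Katz's theorem \cite[Theorem~5.10]{Kat70}, the Gauss--Manin connection has nilpotent \(p\)-curvature at every closed point of \(\operatorname{Spec}R\). The same holds for its summand over \(U'\), and nilpotence extends to \(U\) by density. This proves (2).
\end{proof}

\end{document}
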